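\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\F{{\mathbb F}}
\newcommand\PP{{\mathbb P}}
\newcommand\cA{{\cal A}}
\newcommand\cO{{\cal O}}
\newcommand\fm{{\mathfrak m}}
\newcommand\ff{{\mathfrak f}}
\newcommand\Xt{\widetilde{X}}
\newcommand\Oh{\widehat{\cal O}}
\newcommand\eps{\varepsilon}
\newcommand{\Spec}{\mathop{\rm Spec}}
\newcommand{\Lie}{\mathop{\rm Lie}\nolimits}
\newcommand\qed{\hfill$\square$}

\newtheorem{thm}{Theorem}[section]
\newtheorem{stz}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}

\begin{document}

\title{Regular models of Siegel modular varieties\\ of level $p^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Katz and Mazur \cite{KM} showed that the moduli problem of elliptic
curves with a point of order $p^n$ has a regular model over $\Z_p$.
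For abelian varieties of dimension $g>1$, the singularities of integral
models are well understood only at parahoric level, where they are
those of the local models of de Jong \cite{dJ} and Rapoport and Zink
\cite{RZ}. G\"ortz \cite{G}, extending work of Chai and Norman
\cite{CN}, proved that these models are flat. They are now also known
to be Cohen-Macaulay (see \cite{HSY} and the references there).
Resolutions have been constructed in a number of cases, for instance by
Faltings \cite{F}, Genestier \cite{Ge} and Yang, Zachos and Zhao
\cite{YZZ}.

Much less is known at deeper level. Models of level $\Gamma_1(p)$ can be
built over the parahoric ones by Oort-Tate theory; see Shadrach
\cite{Sh}, Marazza \cite{Ma} and Pappas and Rapoport \cite{PR}. In
\cite{PR} the levels of depth zero, i.e.\ those containing the
pro-unipotent radical of a parahoric subgroup, are singled out as the
range in which one may hope for a systematic theory. At positive depth,
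Drinfeld level structures give regular models when the relevant
$p$-divisible group has dimension one \cite{HT}. In the Siegel case the
primitive elements of Kottwitz and Wake \cite{KW} give finite flat
models, but I know of no regular model in the literature at any level of
positive depth for general $g$.

In this article we construct such a model. We show that for odd $p$ and
every $g$, the moduli space of principally polarized abelian varieties
with a point of order $p^2$ has a regular model over $\Z_p$ whose
special fibre is a divisor with normal crossings. If the point is
replaced by the cyclic group it generates, we obtain in addition
semistable reduction over a finite extension of $\Q_p$.

The starting point is a notion of cyclic group scheme of order $p^2$
over an arbitrary base. (Over a discrete valuation ring, the models of
$\Z/p^2$ were classified by Tossici \cite{T}.) The resulting moduli
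problem is not parahoric, so the theory of local models does not apply
to it directly. However, its singular locus lies in a divisor $Z$ which
is also a closed subscheme of one of the parahoric moduli spaces of
\cite{G}. Linear algebra still describes the first infinitesimal
neighborhood of $Z$. Since $Z$ is a determinantal variety, all terms of
higher order can be removed by a change of coordinates, and the only
singularity that remains is
$$ \varphi_1\eta_2=\varphi_2\eta_1 . $$
The choice of a generator then defines a wildly ramified covering. We
show that after a few explicit blow-ups its normalization has only toric
singularities.

The main theorem and an outline of its proof are in section
\ref{statement}. Section \ref{linear} contains the linear algebra and
the deformation theory, and section \ref{tools} the tools for producing
normal crossings. The theorem is proved in section \ref{proof}.

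\section{The moduli problems of level $p^2$}\label{statement}

Fix an odd prime $p$, an integer $g\ge2$ and an integer $N\ge3$ prime to
$p$. Let $k=\overline{\F}_p$ and $W=W(k)$. Let $\cA$ be the moduli
scheme over $\Z_p$ of principally polarized abelian schemes of dimension
$g$ with level $N$ structure. It is smooth of relative dimension
$d=g(g+1)/2$. We write $f\sim f'$ if $f$ and $f'$ differ by a unit
factor.

We recall the results of Oort and Tate \cite{OT}. Over a $\Z_p$-scheme,
a finite locally free group scheme $H$ of order $p$ is locally given by
parameters $(a,c)$ with $ac=w_p$, where $w_p\in p\Z_p^\times$ is a
constant. We have $H=\Spec\cO[z]/(z^p-az)$, and the Cartier dual
$H^\vee$ has parameters $(c,a)$. A homomorphism $H\to H'$ has the form
$z'=\nu z$ with $a'\nu=a\nu^p$, and the dual homomorphism has the same
coefficient $\nu$. A section of $H$ is called a generator if it
satisfies $z^{p-1}=a$.

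Now let $G_1\subset G$ be commutative finite locally free group schemes
of orders $p$ and $p^2$, and put $G_2=G/G_1$. Denote the parameters of
$G_1$ by $(a_1,c)$ and those of $G_2$ by $(a,c_2)$. Multiplication by
$p$ on $G$ induces a homomorphism $G_2\to G_1$. Let $\nu$ be its
coefficient.

\begin{Def}
The flag $G_1\subset G$ is cyclic if
$a_1=a\nu^{p-1}$ and $c_2=c\nu^{p-1}$.

The scheme $X_0$ classifies points $A$ of $\cA$ with a cyclic flag
$G_1\subset G\subset A$. The scheme $X_1$ classifies in addition a
section of $G$ whose image in $G_2$ is a generator.
\end{Def}

The conditions do not depend on the choice of coordinates. The scheme
$X_0$ is projective over $\cA$, and $X_1$ is finite locally free of
degree $p(p-1)$ over $X_0$. On $X_0$ we have
\begin{equation}\label{pequ}
 w_p=ac\,\nu^{p-1}.
\end{equation}
Over $\Q_p$ a flag is cyclic if and only if $\nu$ is invertible. So the
generic fibres of $X_0$ and $X_1$ are the Siegel modular varieties
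classifying a cyclic subgroup, respectively a point, of order $p^2$.

\begin{thm}\label{mainthm}
i) The schemes $X_0$ and $X_1$ are flat over $\Z_p$, normal, and local
complete intersections. For $g=2$ the scheme $X_0$ is regular. In
general its singular locus is smooth over $\F_p$ and has codimension 3,
and the singularities are ordinary double points.

ii) For $i=0,1$ there is a projective morphism $Y_i\to X_i$, which is an
isomorphism over $\Q_p$, such that $Y_i$ is regular and its special
fibre is a (non-reduced) divisor with normal crossings.

iii) The scheme $Y_0$ can be chosen log smooth over $\Z_p$.
Consequently, over a finite extension of $\Q_p$ its generic fibre has a
semistable model which is projective over $\cA$.
\end{thm}

Sketch of proof. There are four steps.
\begin{itemize}
\item Modulo the square of the ideal of $Z$, the scheme $X_0$ agrees
with a scheme defined by linear algebra (section \ref{linear}).
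\item Every point lifts to characteristic 0 (section \ref{lifting}).
The resulting bound on the dimension lets us determine the complete
local rings of $X_0$ (section \ref{equations}).
\item On a small resolution of $X_0$ we find normal forms for $a$, $c$
and $\nu$ (section \ref{small}). They lead to $Y_0$ (section
\ref{gamma0}).
\item After making a Fitting ideal of $G$ principal, the covering $X_1$
is given by the $p$-th root either of a monomial or of a function with
non-zero differential, up to smaller terms. This leads to $Y_1$ (section
\ref{gamma1}).
\end{itemize}

{\bf Remarks.}
i) The moduli space of subgroups of order $p$ is semistable, with
equation $ac=w_p$ (see \cite{HPR}), and a generator turns this into
$z^{p-1}c=w_p$. Thus for every odd cube-free $M$ prime to $N$, the
Siegel modular variety classifying a point of order $M$ has a regular
model over $\Z[1/N]$ whose fibres have normal crossings.

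ii) The theorem falls short of a full analogue of the theorem of Katz
and Mazur. I do not treat $p=2$, levels $p^n$ with $n\ge3$, or
compactifications, and I do not prove semistable reduction for $X_1$.

iii) For $g=1$, the semistable model at level $\Gamma_0(p^2)$ is due to
Edixhoven \cite{E}.

\medskip
All constructions below are made over $\Z_p$. Local properties are
checked at $k$-valued points, usually on the complete local rings after
base change to $W$, to which we may adjoin power series variables. A
function {\em vanishes} if it lies in the maximal ideal $\fm$. If
$p\in\fm^2$, the differential of a function $f$ is the class in
$\fm/\fm^2$ of $f$ minus a lift of its value. Functions are called {\em
independent} if their differentials are linearly independent.

\section{The linear model}\label{linear}

\subsection{The parahoric locus}

An alternating pairing on a group scheme $H$ of order $p$ is trivial.
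Indeed, the corresponding map $H\to H^\vee$ is the negative of its dual,
so its coefficient is its own negative.

On the closed subscheme $V(\nu)\subset X_0$ we have $G\subset A[p]$. The
Weil pairing is trivial on $G_1\times G_1$, so it induces a homomorphism
$G_2\to G_1^\vee$. Its coefficient $\eps$ satisfies
\begin{equation}\label{epsequ}
 c\,\eps=a\,\eps^p\qquad\text{on }V(\nu).
\end{equation}
Where $\eps$ is invertible, the pairing on $G$ is perfect. Where
$\eps=0$, it factors through $G_2\times G_2$ and is therefore trivial.
Hence the ideal
$$ I=(\nu,\eps) $$
defines the closed subscheme $Z$ on which $G$ is a totally isotropic
subgroup of $A[p]$. This is the subscheme $a_1=c_2=0$ of the moduli
space of parahoric level classifying isotropic flags
$G_1\subset G\subset A[p]$.

Put $A_0=A$, $A_1=A/G_1$ and $A_2=A/G$. Let $H_i$ be the first de Rham
homology of $A_i$ and $F_i\subset H_i$ the Hodge filtration, so that
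$H_i/F_i=\Lie A_i$. For an isogeny of degree $p$, the two Oort-Tate
parameters of the kernel are, up to units, the determinants of the maps
on Lie algebras and on Hodge filtrations. We will also need the first
Fitting ideal
$$ \ff={\rm Fitt}_1(\omega_G), $$
which is generated by the minors of size $g-1$ of $\Lie A_0\to\Lie A_2$.

\subsection{Definition and equations}

Let $V=k^{2g}=E\oplus U$, with $E=\langle e_1,e_2\rangle$ and
$U=\langle e_3,\dots,e_{2g}\rangle$. For $i=1,2$ let $\alpha_i$ be the
endomorphism which kills $e_i$ and fixes the other basis vectors. Let
$\gamma$ be the projection onto $E$. Fix a symplectic form on $V$ with
$\kappa:=\langle e_1,e_2\rangle\in\{0,1\}$. If $\kappa=0$, we take the
standard form, and put
$$\langle u,u'\rangle_2=\langle\gamma u,u'\rangle+\langle u,\gamma u'\rangle.$$
In this case the data are the reduction modulo $p$ of the standard chain
$\Lambda_0\subset\Lambda_1\subset\Lambda_2\subset p^{-1}\Lambda_0$ of
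\cite{G}, and $\langle\ ,\ \rangle_2$ is the reduction of
$p\langle\ ,\ \rangle$ on $\Lambda_2$.

The {\em linear model} $L$ is the $k$-scheme of triples $(F_0,F_1,F_2)$
of subbundles of rank $g$ of $V$ such that $F_0$ is Lagrangian,
$\alpha_1F_0\subset F_1$, $\alpha_2F_1\subset F_2$, and
$$ \det(V/F_0\to V/F_1)=0,\qquad \det(F_1\to F_2)=0 . $$
Let $J\subset\cO_L$ be the ideal defined by the condition
$\gamma F_2\subset F_0$, together with the condition that $F_2$ is
isotropic for $\langle\ ,\ \rangle_2$ if $\kappa=0$.

In six variables $\varphi=(\varphi_1,\varphi_2)$, $\eta=(\eta_1,\eta_2)$,
$v=(v_1,v_2)$ put
$$ q=\varphi_1\eta_2-\varphi_2\eta_1,\qquad
 m_1=\varphi_1v_1+\varphi_2v_2,\qquad m_2=\eta_1v_1+\eta_2v_2, $$
and let $Q=\Spec k[\varphi,\eta,v]/(q-\kappa)$.

\begin{lem}\label{linlem}
The scheme $L$ has pure dimension $d+1$. There are smooth morphisms
$L\leftarrow L'\to Q$, the first one surjective, such that on $L'$:

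i) $\det(F_0\to F_1)\sim\varphi_1$ and $\det(V/F_1\to V/F_2)\sim v_2$;

ii) the minors of size $g-1$ of $V/F_0\to V/F_2$ generate $(v_1,v_2)$;

iii) the condition $\gamma F_2\subset F_0$ is $m_1=0$, and
$J=(m_1,m_2)$ if $\kappa=0$.
\end{lem}

{\em Proof.} The two determinant conditions say that
$F_1\subset\alpha_1V$ and $e_2\in F_1$. So
$F_1=\langle e_2\rangle\oplus M$ with $M\subset U$ of rank $g-1$, and
the inclusions become $F_0\subset E\oplus M$ and $M\subset F_2$.

Let $L'$ classify in addition vectors $n$ and $n'$ such that
$E\oplus M=F_0\oplus\langle n\rangle$, $F_2=M\oplus\langle n'\rangle$,
and $e_1,e_2,n$ are linearly independent. It is smooth and surjective
over $L$, of relative dimension $2g+1$. On $E\oplus M$ let $\varphi$ be
the linear form with kernel $F_0$ and $\varphi(n)=1$, and let
$\eta=\langle n,\cdot\rangle$. These two forms are part of a basis of
the dual, and the symplectic form restricts to $\varphi\wedge\eta$. Put
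$\varphi_i=\varphi(e_i)$, $\eta_i=\eta(e_i)$ and
$\gamma n'=v_1e_1+v_2e_2$. Then $q=\kappa$.

Conversely, a point of $Q$ is lifted to $L'$ by choosing successively
$n$ with $\langle n,e_i\rangle=\eta_i$, a Lagrangian $F_0$ containing
the isotropic plane spanned by the $e_i-\varphi_in$, and the
$U$-component of $n'$, all subject to open conditions. So $L'\to Q$ is
smooth of relative dimension $4g-4+(g-1)(g-2)/2$. This gives the
dimension of $L$.

The cokernels of the three maps in i) and ii) are $\cO/(\varphi_1)$,
$\cO/(v_2)$ and $E/\langle\gamma n'\rangle$. The condition
$\gamma F_2\subset F_0$ means $\varphi(\gamma n')=0$. Finally, if
$\kappa=0$, then $F_2$ is isotropic if and only if $\gamma n'$ is
orthogonal to $E\oplus M$, that is,
$\varphi(\gamma n')=\eta(\gamma n')=0$. \qed

\subsection{Comparison with $X_0$}

Let $x$ be a $k$-point of $V(\nu)$. If $x\in Z$, put $\kappa=0$ and
$I_x=I$. Otherwise put $\kappa=1$ and $I_x=(\nu)$.

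\begin{stz}\label{compare}
There are a point $x'\in L(k)$ and an isomorphism
$$ \Oh_{X_0,x}/I_x^2\ \cong\ \Oh_{L,x'}/J^2 $$
which takes $I_x$ to $J$. After passing to $L'$, it takes the ideals
$(a)$, $(c)$, $(\nu)$, $\ff$ to $(v_2)$, $(\varphi_1)$, $(m_1)$,
$(v_1,v_2)$. It is given by the Hodge filtrations, with respect to a
trivialization of the $H_i$ which is horizontal to first order at $x$.
\end{stz}

{\em Proof.} Put $B=\Oh_{X_0,x}/I_x^2$ and $B_0=B/I_x$. Since $p-1\ge2$,
we have $p=0$ in $B$ by (\ref{pequ}). Over $B_0$ there is an isogeny
$A_2\to A_0$ whose composite with $A_0\to A_2$ is $p$. If $\kappa=0$,
then moreover $p$ times the polarization of $A_0$ descends to $A_2$.

Let $B'\to B_0$ be a surjection of complete noetherian local
$k$-algebras whose kernel has square zero. Evaluate the crystals of the
$A_i$ on $B'$, with all these maps and pairings. The scheme of
isomorphisms between the result and our standard data is smooth and
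surjective over $B'$. For $\kappa=0$ this is \cite{RZ}, theorem 3.16.
For $\kappa=1$, theorem 3.11 of \cite{RZ} takes care of the chain. The
automorphism group of the chain maps smoothly onto the stabilizer of
$\langle e_1\rangle\subset E$, and this stabilizer acts transitively,
with smooth isotropy groups, on the symplectic forms which are
non-degenerate on $E$.

For any lift of the flag to $B'$ we have $\nu^2=0$. So the lift is
cyclic if and only if $a_1=c_2=0$, and these are the determinant
conditions in the definition of $L$. Once a trivialization is chosen,
the theorem of Grothendieck and Messing \cite{Me} therefore identifies
the lifts to $B'$ of the given point of $X_0(B_0)$ with the lifts of the
corresponding point of $L(B_0)$. The lifted group $G$ is killed by $p$
if and only if $A_2\to A_0$ lifts, that is, $\gamma F_2\subset F_0$. For
$\kappa=0$ it is in addition isotropic if and only if the polarization
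of $A_2$ lifts. Together with lemma \ref{linlem}, this shows that the
ideals correspond as claimed.

Take $B'=B$, and choose a trivialization which modulo $\fm^2$ is the
constant one provided by the crystal. We obtain a map
$\Oh_{L,x'}/J^2\to B$. It is bijective on tangent spaces, by the same
description of the lifts from $k$ to the dual numbers. It induces an
isomorphism $\Oh_{L,x'}/J\cong B_0$; this is the usual comparison with
the local model (\cite{dJ}; \cite{RZ}, 3.33).

Now take $B'=\Oh_{L,x'}/J^2$, with a trivialization which lifts the one
over $B_0$ and is constant modulo $\fm^2$. The universal filtrations
give a map $B\to B'$, again bijective on tangent spaces. We thus have
surjections in both directions between two noetherian rings, and they
must be isomorphisms. \qed

\section{Producing normal crossings}\label{tools}

\subsection{Toric singularities}

We use the following results of Kato \cite{K}. Let $R$ be a noetherian
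local ring and $P$ a fine saturated monoid without non-trivial units.
Let $P\to R$ be a homomorphism which sends $P^+=P-\{0\}$ to the maximal
ideal. Then
\begin{equation}\label{kato}
 \dim R\le\dim R/(P^+)+{\rm rk}\,P^{\rm gp}.
\end{equation}
The ring $R$ is called log regular if equality holds and $R/(P^+)$ is
regular. A log regular ring is normal, and its log structure is
determined by the boundary divisor. A scheme which is log smooth over a
log regular one is log regular.

By Nizio{\l} \cite{N}, a quasi-compact log regular scheme has a
projective log blow-up which is regular and whose boundary has strict
normal crossings. Suppose that some functions are part of a regular
system of parameters of $R/(P^+)$. Then at the points of the resolution
above the closed point, they form, together with the equations of the
boundary, part of a regular system of parameters. One sees this by
adding them to the log structure.

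Finally, consider a regular $\Z_p$-scheme of finite type whose special
fibre has normal crossings, and write $w_p=u\prod z_i^{n_i}$ at a
$k$-point, with $u$ a unit. The scheme is log smooth there if some $n_i$
is prime to $p$, or if $du$ is non-zero on the stratum where all the
$z_i$ vanish. Such a log smooth scheme becomes semistable after a finite
base extension and a projective log blow-up \cite{Sa}.

\subsection{Separating two divisors}

\begin{lem}\label{separate}
Let $Y$ be a regular scheme of finite type over $\Z_p$, and let
$T,C,\Delta$ be effective divisors in its special fibre. Assume that
$T+\Delta$ has strict normal crossings, and that $C$ cuts out on $T$ a
divisor whose irreducible components are regular. Assume that at each
$k$-point $C$ has an equation $ty+m$, where $t$ is an equation of $T$,
such that:

a) the equations of the components of $T+\Delta$ through the point,
together with $y$ if it vanishes, belong to a regular system of
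parameters;

b) if $t$ is a unit then $m=0$, and otherwise $m$ is a unit times a
monomial in the parameters other than $t$ and $y$.

Then after successively blowing up irreducible components of $T\cap C$,
the total transform of $T+C+\Delta$ has normal crossings.
\end{lem}

{\em Proof.} We show that two properties persist when $T$ and $C$ are
replaced by their strict transforms and the exceptional divisor is added
to $\Delta$. They are that the total divisor has normal crossings
outside $T$, and that a) and b) hold along $T$.

The center is locally $V(t,z)$, where $z$ is a parameter dividing $m$.
At the points of the new $T$ we have $t=zt'$, and $C$ is given by
$t'y+m/z$, which has the required form.

At the other points of the exceptional divisor we have $z=tz'$, and $C$
is given by $y+z'm/z$. If $y$ vanishes, this function is a unit or can
replace $y$ as a parameter. If $y$ is a unit, the function can vanish
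only if $m/z$ is a unit and $z'\ne0$. In that case $C$ is transversal to
the exceptional line, which near the point lies in all the other
components through it.

Each blow-up leaves $T$ unchanged and lowers the divisor $C|_T$ by one
component. So after finitely many steps $T$ and $C$ are disjoint. \qed

\section{Proof of the main theorem}\label{proof}

\subsection{Lifting the points of the special fibre}\label{lifting}

\begin{stz}\label{lift}
Every $k$-point $x$ of $X_0$ lies in the closure of the generic fibre.
If $\nu(x)\ne0$, then $X_0$ is smooth over $\Z_p$ at $x$.
\end{stz}

{\em Proof.} First suppose that $G$ has no local-local part. The
$p$-divisible group of $A$ is the orthogonal product of its local-local
part, which lifts to $W$ with its polarization, and of its ordinary
part, which contains $G$. Let $\Lambda$ be the Tate module of the
\'etale part. By Serre-Tate theory, the polarized lifts of the ordinary
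part correspond to symmetric pairings
$\theta\colon\Lambda\times\Lambda\to\widehat{\mathbb G}_m$. If $G$ is
\'etale or multiplicative, take $\theta=1$.

Otherwise $G=\mu_p\times\Z/p$ and $G_1=\mu_p$, and the two factors are
given by non-zero elements $\chi\in\Lambda^\vee/p$ and
$\tau\in\Lambda/p$. Choose a symmetric bilinear form $\sigma$ on
$\Lambda/p$ with $\sigma(\tau,\cdot)=\chi$, and put
$\theta=\zeta_p^{\sigma}$. Over $W[\zeta_p]$ the \'etale point $\tau/p$
lifts to a point whose $p$-fold multiple is
$\theta(\tau,\cdot)^{\pm1}=\zeta_p^{\pm\chi}$. This point has order
$p^2$, and the closure of the group it generates lifts $G$.

An extension of $\alpha_p$ by $\alpha_p$ is killed by $p$. So if
$\nu(x)\ne0$, then $G$ is $\mu_{p^2}$ or $\Z/p^2$, and $x$ lifts. Let us
count the first order deformations in characteristic $p$. If
$G=\mu_{p^2}$, then $F_1$ and $F_2$ are the images of $F_0$, and there
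are $d$ parameters. If $G=\Z/p^2$, then $F_0$ and $F_1$ are the inverse
images of $F_2$. The Lagrangian $F_0$ contains the kernel of
$H_0\to H_2$, which is a line, and $F_2$ contains the image of $F_0$.
This leaves $g(g-1)/2+g=d$ parameters. Thus $\Oh_{X_0,x}$ is a quotient
of dimension $d+1$ of a power series ring in $d$ variables over $W$, and
smoothness follows.

Finally let $\nu(x)=0$. For both values of $\kappa$ the subvariety
$V(J)\subset Q$ is irreducible, and $\varphi_1v_2$ does not vanish
identically on it. By proposition \ref{compare}, $x$ lies in the closure
of the locus where $\nu=0$ and $ac\ne0$. There
$G=\mu_p\times\Z/p$. \qed

\subsection{The local equations}\label{equations}

Let $x$ be a $k$-point of $V(\nu)$. Adjoin variables to $\Oh_{X_0,x}$ to
get a ring $R$ with $R/I_x^2\cong\Oh_{L'}/J^2$.

\begin{stz}\label{local}
We have $R=S/(q-\kappa)$, where $S$ is a regular local ring and the
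$\varphi_i,\eta_i,v_i$ are independent elements of $S$. Modulo $I_x^2$,
$$ a\sim v_2,\qquad \ff=(v_1,v_2),\qquad \nu\sim m_1,\qquad
   c\sim\varphi_1+\delta, $$
with $\delta=0$ if $x\notin Z$. If $x\in Z$, then
$\delta\in I\cdot(v_2,\eta_1)$, and in $R$ itself $I=(m_1,m_2)$ and
$\nu\sim m_1$.
\end{stz}

{\em Proof.} Write $\Oh_{L'}=k[[\xi]]/(q-\kappa)$, where the
$\varphi_i,\eta_i,v_i$ are among the variables $\xi$, up to additive
constants. Lift these constants to $W$, and lift the isomorphism to a
surjection $W[[\xi]]\to R$. Let $J\subset W[[\xi]]$ be $(m_1,m_2)$ or
$(m_1)$, as before. By Nakayama's lemma $JR=I_x$. So the kernel contains
elements $p-f_1$ and $q-\kappa-f_2$ with $f_1,f_2\in J^2$. The ring
$S=W[[\xi]]/(p-f_1)$ is regular, with parameters $\xi$, and $R$ is a
quotient of $R^*=S/(q-\kappa-f_2)$.

Let $\kappa=1$. Replacing $\eta$ by $\eta/(1+f_2)$ we get
$R^*=S/(q-1)$, which is regular.

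Let $\kappa=0$. Write $f_2=\rho m_1-\sigma m_2$ with $\rho,\sigma\in J$,
and substitute
$$ \varphi\mapsto\varphi+\sigma\,(v_2,-v_1),\qquad
   \eta\mapsto\eta+\rho\,(v_2,-v_1). $$
This fixes $m_1$ and $m_2$, and it turns $q$ into $q-f_2$. The old and
the new differentials differ by combinations of $dm_1$ and $dm_2$, which
lie in the span of either system. So the new elements are again
independent, and in terms of them $R^*=S/(q)$.

In both cases $R^*$ is a normal domain of dimension $\dim L'$. Since
$\dim L=d+1$, proposition \ref{lift} gives $\dim R\ge\dim L'$. Hence
$R=R^*$.

It remains to normalize $\nu$ when $\kappa=0$. As $\nu\sim m_1$ modulo
$I^2$, we have $\nu\sim m_1+\sigma'm_2$ with $\sigma'\in(m_2)$. The
substitution $\varphi\mapsto\varphi+\sigma'\eta$ preserves $q$, $m_2$,
the ideal $(m_1,m_2)$ and independence, and it achieves $\nu\sim m_1$.
Altogether we have changed $\varphi_1$ by an element of
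$I\cdot(v_2,\eta_1)$. \qed

\medskip
This proves part i) of the theorem for $X_0$. The singular locus is
$\varphi=\eta=0$. At such a point $E$ is orthogonal to the
$(g+1)$-dimensional space $E\oplus M$, which is impossible for $g=2$.

\subsection{A small resolution}\label{small}

Let $\Xt\to X_0$ be the blow-up of the ideal quotient $I'=((\nu):I)$. It
is an isomorphism outside $Z$. At a point of $Z$ we have
$I'=(\varphi_1,\varphi_2)$. Indeed $\varphi_im_2=\eta_im_1$ in $R$, and
the ideal $(\varphi_1,\varphi_2)$, if proper, is a prime ideal
containing $m_1$ but not $m_2$. So over $R$ the blow-up is given by
\begin{equation}\label{blowup}
 \varphi=t\,u,\qquad \eta=r_0\,u,\qquad u=(u_1,u_2),
\end{equation}
with $u_1=1$ or $u_2=1$ according to the chart. The functions
$t,r_0,v_1,v_2$ and the slope of $u$ are independent. In particular
$\Xt$ is regular.

At any point of $\Xt$ let $t$ be a generator of $I'\cO_{\Xt}$, and
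define $w$ by $\nu=tw$. Over $Z$ we have
$$ w\sim w_0:=u_1v_1+u_2v_2,\qquad I\cO_{\Xt}=w\cdot(t,r_0). $$
If $t$ vanishes, lift $\eps$ to the local ring of $X_0$ and write
$\eps=rw$. The ideal $(t,r)$ is $(t,r_0)$ over $Z$, and the unit ideal
elsewhere. By (\ref{epsequ}) we have $c-a\eps^{p-1}\in I'$, so that
\begin{equation}\label{cequ}
 c=ty+a\,(rw)^{p-1}
\end{equation}
for some function $y$. If $t$ is a unit, we put $r=0$ and $y=c/t$, and
omit $r$ from the lists below.

\begin{stz}\label{types}
For a suitable lift of $\eps$, each $k$-point of $\Xt$ is of one of the
following types. In each case, those of the listed functions which
vanish are part of a regular system of parameters.

(A) $w$ is a unit and $\ff=(1)$. The list is $a,y,t,r$.

(B) $w$ vanishes, $y$ is a unit and $\ff=(a,w)$. The list is $a,w,t,r$.

(C) $w$ and $y$ vanish. After multiplying $w$ by a unit, we have
$a\sim w-by$ and $\ff=(w,b)$ for some function $b$. The list is
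$w,y,b,t,r$.

If $\nu$ vanishes and $a$ does not, then $s=v_1/v_2$ is independent of
the vanishing functions in the list.
\end{stz}

{\em Proof.} Let $x$ be the image of the point in $X_0$. If
$\nu(x)\ne0$, we have type (A) by proposition \ref{lift} and
(\ref{pequ}).

{\em First case: $\nu(x)=0$ and $x\notin Z$.} Here $w$ and $r$ are
units, $\varphi_1,\varphi_2,v_1,v_2$ are independent on $X_0$, and $dt$
is a non-zero multiple of $dm_1$. If $a$ is a unit, we can make $y$ a
unit by changing the lift of $\eps$. Also $dm_1$ involves $d\varphi_2$,
so $t$ and $s$ are independent. If $a$ vanishes, then so does $c$. Since
$a$ and $c$ are independent, (\ref{cequ}) shows that $y$ is a unit and
that $a,t$ are independent. The latter forces $v_1\ne0$, so $\ff=(1)$.
In both situations we have type (A).

{\em Second case: $x\in Z$ and $w$ vanishes.} By proposition
\ref{local} and (\ref{cequ}), there is a unit $e\in R$ with
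\begin{equation}\label{yequ}
 e\,ty\equiv tu_1+\delta \pmod{w^2},\qquad \delta\in w\cdot(v_2,u_1).
\end{equation}
As $t$ is not a zero divisor modulo $w$, we get $ey=u_1+wy_1$ for some
$y_1$.

If $u_1$ is a unit, then so is $y$, and $(v_1,v_2)=(w,v_2)$. Since
$a\sim v_2$ and $\ff=(v_1,v_2)$ modulo $w^2$, Nakayama's lemma gives
type (B). If $v_2\ne0$, then $dw$ involves the differential of the slope
of $u$, which gives the claim about $s$.

If $u_1$ vanishes, take $u_2=1$. Then $v_2=w_0-u_1v_1$ lies in
$(w,u_1)$. By (\ref{yequ}) the same holds for $ty_1$, hence for $y_1$.
Thus $ey\equiv u_1$ modulo $w\cdot(w,u_1)$. With $b=ev_1$ we get
$a\sim(\text{unit})\cdot w-by$. Moreover $\ff=(w,b)$, again by
Nakayama's lemma. This is type (C).

{\em Third case: $x\in Z$ and $w$ is a unit.} Now $t$ and $r_0$ vanish,
so the fibre over $x$ is the line $\PP^1$ with coordinates $(u_1:u_2)$.
Also $v\ne0$, so $\ff=(1)$. Modulo $(t,r_0)^2$ we have
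$$ e\,ty\equiv tu_1+v_2w_0(\rho_1t+\rho_2r_0) $$
with $e\in R^\times$ and $\rho_1,\rho_2\in R$. Comparing the
coefficients of $t$, we find
\begin{equation}\label{yfibre}
 ey\equiv u_1+\rho_1v_2\,w_0\pmod{(t,r_0)}.
\end{equation}
If $v_2$ vanishes, then $u_1$ is a unit, and so is $y$. Otherwise $a$ is
a unit, and the right hand side of (\ref{yfibre}) restricts to a
non-zero linear form on the fibre. So $y$ has at most a simple zero
along the fibre, on which $t,r,s$ are constant. We have type (A). \qed

\subsection{The model $Y_0$}\label{gamma0}

By (\ref{cequ}), the restriction of $y$ to $V(w)$ is $c/t$. So $(w,y)$
is a globally defined ideal on $\Xt$. It defines a regular subscheme,
consisting of the points of type (C). Let $X'\to\Xt$ be its blow-up, and
let $\Delta$ be the reduced divisor of $aw$ on $X'$.

In the chart $w=yw'$ we have $a\sim y(w'-b)$. At the remaining point of
the exceptional line we have $y=wy'$ and $a\sim w$. So $\Delta$ has
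strict normal crossings. If $\mu$ generates $(w,y)$ on $X'$ and
$y'=y/\mu$, then
\begin{equation}\label{form}
 c=\mu\,(ty'+r^{p-1}n),\qquad n\sim aw^{p-1}/\mu .
\end{equation}
Furthermore:
\begin{quote}
$(*)$ \ Up to units, $\mu$ and $n$ are monomials in the equations of
$\Delta$. These equations, together with those of $t,y',r$ which vanish,
are part of a regular system of parameters.
\end{quote}
So lemma \ref{separate} applies to $T=V(t)$, $C=V(c/\mu)$ and $\Delta$.
By (\ref{pequ}), their union is the special fibre. Let $Y_0$ be the
resulting scheme. This proves part ii) for $i=0$.

We show that $Y_0$ is log smooth. In the special fibre of $X'$ the
divisors $T$ and $C$ have multiplicities $p-1$ and $1$, and the
components of $\Delta$ have multiplicities $1$, $p-1$ or $p+1$. Blowing
up $V(t,z)$ produces a component whose multiplicity is $p$ plus that of
$V(z)$. So the multiplicities divisible by $p$ belong precisely to the
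chain of $p-1$ divisors obtained from the center $V(t,r)$.

Consider a point which lies on no components other than these. There $a$
and $w$ are units, we are in the third case of the proof of proposition
\ref{types}, and
$$ w_p=\nu^p\cdot\frac{ac}{\nu},\qquad
 \frac{ac}{\nu}=\frac{ay}{w}+a^2w^{p-2}\,\frac{r^{p-1}}{t}. $$
The function $ac/\nu$ is a unit, and we have to show that its
differential on the stratum is non-zero. If $r^{p-1}/t$ is a unit, it is
a coordinate along the exceptional line of the last blow-up, and we are
done. Otherwise it is zero on the stratum, which is smooth over
$V(t,r)\subset\Xt$. By (\ref{yfibre}), the restriction of $ay/w$ to the
fibre of $\Xt\to X_0$ is a non-constant affine function of $u_1/w_0$.
This is a coordinate on the fibre, because $v_2\ne0$. Part iii) follows.

\subsection{The model $Y_1$}\label{gamma1}

We first write down equations for $G$.

\begin{lem}\label{Gequ}
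Over the local ring of a point of $X_0$ at which $a$ vanishes,
$$ \cO_G=\cO[z_1,z_2]/(z_2^p-az_2,\ z_1^p-a_1z_1-z_2h), $$
where $h=\sum_{i<p,\,j<p-1}h_{ij}z_1^iz_2^j$. We have $\ff=(a,h_{00})$,
and all the $h_{ij}$ lie in $\ff$.
\end{lem}

{\em Proof.} Let $z_2$ be the Oort-Tate coordinate of $G_2$, and let
$z_1$ lift that of $G_1$. The ring $\cO_G$ is local and free over
$\cO_{G_2}$, with basis $1,z_1,\dots,z_1^{p-1}$, and $G_1=V(z_2)$. This
gives the equations, and their linear terms give $\ff$. Modulo $\ff$ we
have $p=0$, and $\Omega^1_G$ is free with basis $dz_1,dz_2$. So the
partial derivatives of $z_2h$ are zero modulo $\ff$. As $z_2h$ has
degree less than $p$ in each variable, $h$ is zero modulo $\ff$. \qed

\medskip
Starting from $X'$, blow up the intersection of the strict transforms of
$V(a)$ and $V(w)$, and then blow up the ideal $\ff$. Call the result
$X''$, and denote the reduced divisor of $aw$ again by $\Delta$. By the
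{\em stratum} of a point we now mean the common zero locus of those of
$t,y',r$ and of the equations of $\Delta$ which vanish at the point.

\begin{lem}\label{prepared}
The scheme $X''$ is regular, $\Delta$ has strict normal crossings, and
$(*)$ holds. At a $k$-point where $a$ vanishes, write $\ff=(f)$ and
$a=fa_0$. Then one of the following holds.

i) $a_0$ vanishes and is, up to a unit, a product of distinct equations
of $\Delta$.

ii) $a_0$ is a unit, $w$ vanishes, and $\beta=h_{00}/a$ has non-zero
differential on the stratum.
\end{lem}

{\em Proof.} We go through the types of proposition \ref{types}. The
centers will involve only $b$ and equations of $\Delta$, so the first
assertions can be read off from the charts.

For type (A) nothing is blown up, and $a_0=a$.

Consider type (C). If $b$ is a unit, nothing is blown up and $a_0=a$,
which gives i). Let $b$ vanish. At the points of $X'$ with $w'\ne0$,
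including $w'=\infty$, we have $a\sim w$ and $\ff=(w,b)$. Above the
point $w'=0$ we first blow up $(w',b)$. In the chart $w'=bw''$ we find
$\ff=(b)$ and $a_0\sim y(w''-1)$, which gives i). At the remaining point
$b=w'b''$, $a\sim yw'$ and $\ff=w'\cdot(y,b'')$.

So the last blow-up has center $(w,b)$ or $(y,b'')$. On each of its
exceptional lines there is one point where i) holds. On the rest of the
line $a_0$ is a unit and $b/a$ is an affine coordinate. Since
$(a,h_{00})=(a,b)$ on $\Xt$, the function $\beta$ is an affine
coordinate too. This part of the line lies in a stratum, so ii) holds.

For type (B) with $a$ vanishing, we blow up $(a,w)=\ff$. The same
argument applies to every point of the exceptional line except the one
on the strict transform of $V(w)$.

For this last point, identify the strict transform with $V(w)$. There
$p=\nu=0$ and $\ff=(a)$. The Frobenius of $G$ is
$(z_1,z_2)\mapsto a\cdot(z_2h/a,\ z_2)$, and its composite with the
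Verschiebung is zero. Expand this identity modulo $a^2$, divide by $a$
and take the coefficient of $z_2$. We find that over $V(a,w)$, where
$\Lie G$ is free of rank 2, the vector $(\beta,1)$ lies in the kernel of
the Verschiebung $(\Lie G)^{(p)}\to\Lie G$.

The Verschiebung of $A_0$ embeds $(\Lie A_0)^{(p)}$ into $H_0$ as the
conjugate filtration. This embedding is functorial, and horizontal for
the canonical connection on the Frobenius pull-back. Its composite with
$H_0\to\Lie A_0$ is the Verschiebung on Lie algebras. For reasons of
rank it identifies $(\Lie G)^{(p)}$ with $E=\ker(H_0\to H_2)$. So the
line spanned by $(\beta,1)$ lies in $E\cap F_0$, which is the kernel of
$\varphi=tu$. As $t$ is not a zero divisor on $V(a,w)$, this line is the
kernel of $u$.

We have $(a,w)=(v_1,v_2)$ here, so by (\ref{blowup}) the slope of $u$
has non-zero differential on the stratum. Our trivialization of $H_0$ is
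horizontal to first order. Hence the line is not horizontal along the
stratum, and this means that $d\beta\ne0$. \qed

\begin{stz}\label{logreg}
Let $Y''$ be the normalization of $X''$ in the generic fibre of $X_1$.
Then $Y''$ is log regular, with the inverse image of $\Delta$ as
boundary. At each $k$-point, with monoid $P$, those of $t,y',r$ which
vanish are part of a regular system of parameters of
$\cO_{Y''}/(P^+)$.
\end{stz}

{\em Proof.} We work over the strict henselization of $X''$ at a
$k$-point.

{\em First case: $a$ is a unit.} The choice of a generator of $G_2$ is
an \'etale covering, and its lifts to $G$ form a $G_1$-torsor. If $\nu$
is a unit, this torsor is \'etale. If $\nu$ vanishes, it is enough to
show that the torsor is regular over the stratum. Its fibre has a
one-dimensional tangent space, so we need a tangent vector of the
stratum which does not lift to it.

The stratum lies in $V(\nu)$. Hence a section of the torsor over the
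dual numbers generates an \'etale subgroup of order $p$ of $G$. Then
$A_0\to A_2$ factors through an isogeny $A'\to A_2$ with kernel
isomorphic to $G_1$. As $a_1=0$, the bundle $F_2$ lies in the image of
the homology of $A'$. This image is a horizontal hyperplane containing
the image $U$ of $H_0$. So the line $\gamma F_2$ is constant, and $ds=0$
on the tangent vector. By proposition \ref{types}, the stratum has a
tangent vector with $ds\ne0$, as required.

From now on let $a$ vanish. Let $R_1$ be a local ring of the
normalization in the tame covering $z_2^{p-1}=a$. Since $a$ is a
monomial up to a unit, $R_1$ is log regular and has the same stratum.
Let $P$ be its monoid. The equations of $\Delta$ generate a subgroup of
$P^{\rm gp}$ of index prime to $p$. By lemma \ref{Gequ} it remains to
adjoin a root of
\begin{equation}\label{wild}
 z_1^p-(\nu z_2)^{p-1}z_1=z_2f\,h',\qquad h'=h/f .
\end{equation}

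{\em Second case: $a_0$ is a unit.} Take $f=a$ and put $z_1=z_2z$. The
equation becomes
$$ z^p-\nu^{p-1}z=h'(z_2z,z_2), $$
which defines a free $R_1$-algebra of rank $p$. Over the stratum it
reads $z^p=\beta$, and this is regular by lemma \ref{prepared}. So the
algebra is log regular with monoid $P$, and the claim about $t,y',r$
holds. In particular it is normal.

{\em Third case: $a_0$ vanishes.} Then $h'$ is a unit. Let $\bar R$ be a
local ring of the normalization of (\ref{wild}), and put $\xi=z_2/z_1$.
As $z_2f=z_2^p/a_0$, division by $z_1^p$ gives
$$ h'\xi^p=a_0\,(1-(\nu\xi)^{p-1}). $$
So $\xi$ lies in the maximal ideal of $\bar R$, and
$$ z_1^p=e\,z_2f,\qquad
   e=\frac{h'}{1-(\nu\xi)^{p-1}}\in R_1[z_1,\xi]^\times. $$
The class of $z_2f$ in $P^{\rm gp}$ is $m=p[z_2]-[a_0]$. By lemma
\ref{prepared} it is not divisible by $p$. Let $P'$ be the saturation of
$P$ in the lattice $P^{\rm gp}+\Z\cdot m/p$.

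Each element of this lattice is uniquely of the form $im/p+l$ with
$0\le i<p$ and $l\in P^{\rm gp}$. Attach to it the product of $z_1^i$
with the monomial $l$. Let $R_2$ be generated over $R_1[z_1,\xi]$ by the
elements attached to $P'$. Their $p$-th powers are integral, so
$R_2\subset\bar R$. The assignment is multiplicative up to units of
$R_2$. Using it on a basis of the lattice, we get a homomorphism
$P'\to R_2$ which agrees with it up to units.

The $R_1$-algebra $R_2$ is generated by elements of the ideal $(P'^+)$.
So $R_2/(P'^+)$ is a quotient of the regular ring $R_1/(P^+)$, and by
(\ref{kato}) the two are equal. Thus $R_2$ is log regular. It is
therefore normal, and $R_2=\bar R$. \qed

\medskip
Now resolve $Y''$ by a log blow-up, as in section \ref{tools}. The
result is regular, and (\ref{form}) and $(*)$ hold on it with $\Delta$
replaced by the boundary. Lemma \ref{separate} then yields a regular
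scheme $Y_1$ whose special fibre has normal crossings. It is projective
over $X_1$ and has the same generic fibre. This proves part ii).

Finally, $X_1$ is finite flat and a relative complete intersection over
$X_0$. So it is flat over $\Z_p$ and a local complete intersection. By
proposition \ref{types}, one of $a$ and $\nu$ is a unit at each generic
point of the special fibre of $X_0$. Above the regular points where $a$
is a unit, $X_1$ is regular by the first case above. Where $\nu$ is a
unit and $a$ vanishes, we have $a\sim p$ and $\ff=(1)$. Then
$z_2^{p-1}=a$ and (\ref{wild}) show that $p$ and $z_2$ are multiples of
$z_1$, so $X_1$ is regular there as well. By Serre's criterion $X_1$ is
normal, and theorem \ref{mainthm} is proved. \qed

\end{document}
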